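\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,mathtools}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\title[Volumes and log discrepancies]{Volumes of K-semistable Fano varieties via the successive minima of log discrepancies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dv}{div}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
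\newcommand{\cK}{\mathcal{K}}

\begin{document}

\begin{abstract}
We show that the singularities of a K-semistable Fano variety determine its volume, up to a factor depending only on the dimension. The divisors of small log discrepancy define $n$ successive minima, and the volume is comparable to their product. Their reciprocals are comparable to the degrees in which the anticanonical maps gain dimension. For an arbitrary $\epsilon$-lc Fano $n$-fold we obtain birationality in degree $O(1/\epsilon)$ and the volume bound $c\,\epsilon^n$, both of optimal order. As applications, we bound the singularities of the degenerations given by higher rank finite generation, and we estimate the local volume of any klt singularity from both sides in terms of a Koll\'ar component.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\Delta)$ be a complex log Fano pair of dimension $n$, let $L=-(K_X+\Delta)$, and let $R$ be the section ring of $L$. The higher rank finite generation theorems of \cite{LXZ22,XZ25}, extended in \cite{Che25}, turn the minimizing valuations of K-stability into degenerations $X_0=\mathrm{Proj}(\mathrm{gr}_vR)$. Such a degeneration preserves the volume $L^n$, but it changes the singularities. One would like to know how the volume and the singularities are related.

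For K-semistable Fano varieties, the boundedness theorems of Birkar \cite{Bir21} and Jiang \cite{Jia20} give a qualitative answer: the volume tends to zero exactly when the minimal log discrepancy does. They do not describe the collapsing regime, where both tend to zero and the varieties leave every bounded family. In this paper we give an estimate that is uniform over all K-semistable Fano varieties of a given dimension.

\subsection{The volume problem}
Fix positive integers $n$ and $q$. All log Fano pairs $(X,\Delta)$ below are klt of dimension $n$, with coefficients in the hyperstandard set
\[
\Phi_q=\Big\{1-\frac{a}{ql} : a,l\in\Z,\ 0\le a\le q,\ l\ge1\Big\}.
\]
This covers Fano varieties, standard coefficients, and all pairs with $q\Delta$ integral. Write $A(E)=A_{X,\Delta}(E)$ for the log discrepancy. Let $\mld(X,\Delta)\in(0,1]$ be its minimum over all prime divisors on or over $X$.

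\begin{defn}\label{def:minima}
For $0<t<1$, consider the graded subalgebra
\[
R^{(t)}=\bigoplus_m\big\{s\in H^0(X,mL): \ord_E(s)\ge mA(E)\text{ for all $E$ with }A(E)\le t\big\},
\]
where $m$ is sufficiently divisible, and let $\kappa(t)$ be its Iitaka dimension. The \emph{successive minima of log discrepancies} are
\[
\tau_d=\tau_d(X,\Delta)=\sup\{t\in(0,1):\kappa(t)\ge d\},\qquad d=1,\dots,n.
\]
\end{defn}

Geometrically, extract the finitely many divisors with $A(E)\le t$ and raise their coefficients to $1$. This gives a pair $(Y_t,B_t)$, and $\kappa(t)$ is the Iitaka dimension of $-(K_{Y_t}+B_t)$. Clearly
\[
1\ge\tau_1\ge\dots\ge\tau_n\ge\mld(X,\Delta).
\]
Let $m_d=m_d(X,\Delta)$ be the least $m>0$ such that $|\lfloor mL\rfloor|$ defines a map with image of dimension at least $d$. We write $a\asymp b$ if $a/b$ lies between two positive constants.

\begin{thm}[Theorem \ref{thm:volume}]\label{main1}
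Let $(X,\Delta)$ be K-semistable. Then
\[
(-K_X-\Delta)^n\asymp\tau_1\tau_2\cdots\tau_n,\qquad m_d\asymp\frac1{\tau_d}\quad(1\le d\le n),\qquad \tau_n\asymp\mld(X,\Delta),
\]
with constants depending only on $n$ and $q$. The same holds for all pairs with $\alpha(X,\Delta)\ge\alpha_0>0$, with constants depending also on $\alpha_0$.
\end{thm}

\begin{rem}
(1) In particular $c\cdot\mld^n\le L^n\le C\cdot\mld$ for K-semistable pairs, and both exponents are optimal (Example \ref{ex:toric}). Upper bounds of this kind are known through local volumes \cite{Liu18,BJ20,Han26}. The theorem locates the volume within this range.

(2) For toric quotients of $(\mathbb P^1)^n$, the first estimate is Minkowski's second theorem, up to the value of the constants. In general no lattice is present (Example \ref{ex:cubic}).

(3) Ambro and Ito \cite{AI20} proved a Minkowski theorem for arbitrary line bundles, with minima defined by multiplicities at a very general point. It is the closest earlier result, and our terminology follows it. The point here is that for K-semistable pairs the minima can be read from the divisors of small log discrepancy.
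\end{rem}

\subsection{Effective birationality}
The last minimum is meaningful without any stability assumption.

\begin{thm}[Theorem \ref{thm:bir}]\label{main2}
There are constants $N$ and $C$, depending only on $n$ and $q$, such that for every log Fano pair $(X,\Delta)$:
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item $|\lfloor mL\rfloor|$ is birational for every multiple $m$ of $N$ with $m\ge C/\tau_n$, and $m_n\asymp1/\tau_n$;
\item $L^n\ge\tau_n^n/C$;
\item $\min\{1,\alpha(X,\Delta)\}\cdot\tau_n\le C\mld(X,\Delta)$.
\end{enumerate}
\end{thm}

So if $X$ is an $\epsilon$-lc Fano $n$-fold, then $|-mK_X|$ is birational for some $m\le C_n/\epsilon$, and $(-K_X)^n\ge c_n\epsilon^n$. This is the optimal dependence on $\epsilon$ in \cite[Thm.\ 1.2]{Bir19}. This part of the paper is a fairly short deduction from Birkar's results. For sharp volume bounds on surfaces of Picard rank one see \cite{Bie26}, and for optimal upper bounds in all dimensions see \cite{BDY26}.

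\begin{proof}[Sketch of the proof of Theorem \ref{main1}]
Choose a bounded complement $B=\Delta+D$. Every divisor of small log discrepancy is an lc place of $(X,B)$, and its log discrepancy is its coefficient in the pullback of $D$. For small $t$, the algebra $R^{(t)}$ defines a fibration $X\dashrightarrow Z_t$. Its fibers can be arbitrarily singular. We realize it as a log Calabi--Yau fibration whose \emph{vertical} log discrepancies are bounded below. By a theorem of Birkar and Chen \cite{BC24}, the base $Z_t$ then has bounded singularities and the fibration has bounded multiplicities.

On $Z_t$, a single pseudo-effective threshold determines a new scale $t'>t$. Sections of degree about $1/t'$ generate the function field of $Z_t$, while a Mori fiber space shows that $\kappa(t')<\kappa(t)$. The bound on $\alpha$ shows that no vertical lc place has log discrepancy much smaller than $t'$, so the argument can be repeated at $t'$. After at most $n$ steps we get $m_d\asymp1/\tau_d$ and the lower bound on the volume. The fibers of $Z_t\dashrightarrow Z_{t'}$ have bounded models, and the canonical bundle formula then gives the upper bound one step at a time.
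\end{proof}

\subsection{The singularities of degenerations}
We now return to $X_0=\mathrm{Proj}(\mathrm{gr}_vR)$.

\begin{thm}[Theorem \ref{thm:degen}]\label{main3}
Let $(X,\Delta)$ and $(X_0,\Delta_0)$ be fibers of a $\Q$-Gorenstein family $(\mathcal X,\mathcal D)$ of log Fano pairs over a smooth connected curve, with $q\mathcal D$ integral. Then
\[
m_d(X_0,\Delta_0)\asymp m_d(X,\Delta)\ \text{ for all }d,\qquad
\mld(X_0,\Delta_0)\ge c\cdot\min\{1,\alpha(X_0,\Delta_0)\}\cdot\mld(X,\Delta),
\]
with constants depending only on $n$ and $q$.
\end{thm}

This applies to the degeneration by a special valuation of any rank, since that is also the central fiber of a special test configuration \cite{LXZ22}. For example, an optimal destabilization of a K-unstable pair preserves the stability threshold $\delta(X,\Delta)$ \cite{BLZ22}, and $\alpha\ge\delta/(n+1)$ \cite{BJ20}. Hence it satisfies $\mld(X_0,\Delta_0)\ge c\,\delta(X,\Delta)\mld(X,\Delta)$. If both fibers are K-semistable, then all their minima $\tau_d$ are comparable, and so are their minimal log discrepancies.

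Locally, finite generation and Theorem \ref{main1} give the following.

\begin{cor}[Corollary \ref{cor:local}]\label{main4}
Let $x\in(X,\Delta)$ be a klt singularity of dimension $n+1$ with $q\Delta$ integral. Then there is a Koll\'ar component $E$ over $x$, with different $\Delta_E$, such that
\[
\hvol(x,X,\Delta)\asymp A_{X,\Delta}(E)\prod_{d=1}^n\tau_d(E,\Delta_E),
\]
with constants depending only on $n$ and $q$.
\end{cor}

\begin{rem}
Our constants come from Birkar's boundedness theorems and are not explicit. Finite generation is used only in the two applications above.
\end{rem}

\section{Preliminaries}

\subsection{Birational geometry}
We work over $\bC$ and follow \cite{KM98}. By \cite{BCHM}, a projective variety of Fano type has a small $\Q$-factorialization, on which any MMP can be run and nef $\Q$-divisors are semi-ample. The image of such a variety under a contraction is again of Fano type \cite{PS09}.

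For a log Fano pair, $\alpha(X,\Delta)=\inf_E A(E)/T(E)$, where $T(E)$ is the pseudo-effective threshold of $L$ with respect to $E$. If the pair is K-semistable, then $\alpha\ge1/(n+1)$ \cite{BJ20}.

If $(Y,\Lambda)$ is klt and $P$ is semi-ample, then there is $0\le H\sim_\Q P$ with
\begin{equation}\label{eq:general}
A_{Y,\Lambda+H}\ge\tfrac12A_{Y,\Lambda}.
\end{equation}
Indeed, take $H=H_0/l$ with $l\ge2$ and $H_0\in|lP|$ general, so that $(Y,\Lambda+H_0)$ is lc.

\begin{thm}[Birkar]\label{thm:birkar}
Given $n$ and $\delta>0$, there is an integer $C$ with the following properties.
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item Let $Z$ be a projective $\delta$-lc variety of dimension at most $n$. Let $P$ be nef and big, with $P-K_Z$ pseudo-effective. Suppose $P=P_1+P_2$, where $P_1$ is integral and pseudo-effective, and $P_2\ge0$ has all nonzero coefficients at least $1$. Then $|\lfloor CP\rfloor|$ is birational.
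\item Let $(G,H)$ be a projective $\delta$-lc pair of dimension $e\le n$, with $K_G+H\sim_\Q0$ and $H$ big and $\Q$-Cartier. Then $G$ has a very ample divisor $J$ with $J^e\le C$ and $J+K_G$ pseudo-effective. Moreover, $(G,H+\Gamma/C)$ is klt for all $0\le\Gamma\sim_\Q H$.
\end{enumerate}
\end{thm}

Part (1) is the general form of \cite[Thm.\ 1.1]{Bir23a} proved in \S4 there. Part (2) follows from \cite[Cor.\ 1.2 and Thm.\ 1.8]{Bir21}.

Let $g\colon Y\to Z$ be a contraction of normal projective varieties. Let $(Y,\Lambda)$ be a pair that is lc over the generic point of $Z$, with $K_Y+\Lambda\sim_\Q g^*P$. On each birational model $\sigma\colon Z'\to Z$, the canonical bundle formula reads
\[
\sigma^*P\sim_\Q K_{Z'}+\Lambda_{Z'}+M_{Z'}.
\]
The coefficient of a prime divisor $u$ in the discriminant $\Lambda_{Z'}$ is $1-\inf_v A_{Y,\Lambda}(v)/e_v$. Here $v$ runs over the prime divisors over $Y$ such that $\ord_v$ restricts to a positive multiple $e_v\ord_u$. In particular $\Lambda_Z\ge0$. The moduli part $M_{Z'}$ is nef on every sufficiently high model \cite{FG14}.

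\begin{thm}[Birkar--Chen]\label{thm:BC}
Given $n$ and $\epsilon>0$, there is $\delta>0$ with the following property. In the situation above, suppose that $Y$ is of Fano type of dimension at most $n$ and that $(Y,\Lambda)$ is klt. Suppose also that $A_{Y,\Lambda}(v)\ge\epsilon$ for every prime divisor $v$ over $Y$ whose center does not dominate $Z$. Then there is $H\ge\Lambda_Z$ such that $(Z,H)$ is $\delta$-lc and $K_Z+H\sim_\Q P$. In particular, the components of $g^*\Gamma$ dominating a prime divisor $\Gamma\subset Z$ have multiplicity at most $1/\delta$.
\end{thm}

\begin{proof}
The main theorem of \cite{BC24}, which extends \cite{Bir23b}, says that under these hypotheses the coefficients of every $\Lambda_{Z'}$ are at most $1-\delta'$, for some $\delta'=\delta'(n,\epsilon)>0$. It remains to choose $H$.

On a high model, $M_{Z'}$ is the pullback of a nef and big divisor \cite[Thm.\ 3.3]{Amb05}. So it is $\Q$-linearly equivalent to a semi-ample divisor plus an arbitrarily small multiple of a fixed effective divisor. Choose the semi-ample part general, add $\Lambda_{Z'}$, and push forward to $Z$. This gives $H$ with $\delta=\delta'/4$.
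\end{proof}

\subsection{Complements and rational functions}\label{ss:setup}
Let $(X,\Delta)$ be a log Fano pair. By \cite[Thm.\ 1.7]{Bir19} there are a multiple $N=N(n,q)$ of $q$ and a boundary $B\ge\Delta$ such that $(X,B)$ is lc and $N(K_X+B)\sim0$. Put
\[
D=B-\Delta\sim_\Q L,\qquad \rho=\frac1{2N^2}.
\]
An \emph{lc place} will always mean a prime divisor $E$ over $X$ with $A_{X,B}(E)=0$. It satisfies $\ord_E(D)=A(E)$. We record two facts.
\begin{itemize}[nosep]
\item Every $E$ with $A(E)<1/N$ is an lc place, since $A_{X,B}(E)\in\frac1N\Z$.
\item A component of $D$ that is not an lc place has coefficient greater than $\rho$. Indeed, its coefficient $1-a/(ql)$ in $\Delta$ is at most $1-1/N$. So $l\le N$, and its coefficient in $D$ lies in $\frac1{Nl}\Z$.
\end{itemize}

For positive multiples $m$ of $N$, set
\[
V_m=\{f\in\bC(X):\dv(f)+mD\ge0\}\simeq H^0(X,\lfloor mL\rfloor).
\]
These spaces increase with $m$, contain $1$, and satisfy $V_mV_{m'}\subset V_{m+m'}$. Let $d(m)$ be the transcendence degree of $\bC(V_m)$. Restricting to multiples of $N$ changes $m_d$ by a factor of at most $N$. So from now on, \emph{$m_d$ denotes the least multiple $m$ of $N$ with $d(m)\ge d$.}

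For $0<t<\rho$, define
\[
\cA_t=\Big\{f\in\bigcup_mV_m:\ord_E(f)\ge0\text{ whenever }A(E)\le t\Big\},\qquad \cK_t=\mathrm{Frac}(\cA_t).
\]
Then $R^{(t)}_m\simeq V_m\cap\cA_t$, so $\kappa(t)$ is the transcendence degree of $\cK_t$. The fields $\cK_t$ decrease with $t$, and only finitely many of them occur. We call a prime divisor $E$ over $X$ \emph{$\cK_t$-vertical} if $\ord_E$ is nontrivial on $\cK_t$.

\begin{lem}\label{lem:easy}
We have $m_d\ge\rho/\tau_d$ for all $d$, and $L^n\ge(m_1\cdots m_n)^{-1}$.
\end{lem}

\begin{proof}
For the first claim we may assume $\tau_d<\rho$. Let $\tau_d<t<\rho$ and $m<1/t$. If $f\in V_m$ and $A(E)\le t$, then $\ord_E(f)\ge-mA(E)>-1$. Thus $V_m\subset\cA_t$, and $d(m)\le\kappa(t)<d$. Hence $m_d\ge1/\tau_d$.

For the second claim, choose algebraically independent $f_d\in V_{m_d}$ inductively. The monomials $\prod f_d^{a_d}$ with $\sum a_dm_d\le m$ are linearly independent in $V_m$. Their number is asymptotic to $m^n/(n!\,m_1\cdots m_n)$.
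\end{proof}

\subsection{An adapted dlt model}

\begin{lem}\label{lem:dlt}
There is a $\Q$-factorial dlt modification $\pi\colon(Y,B_Y)\to(X,B)$ such that:
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item every $E$ with $A(E)<\rho$ is a divisor on $Y$;
\item for each $t<\rho$ and each $\cK_t$-vertical lc place $v$, some $\cK_t$-vertical component $E$ of $\lfloor B_Y\rfloor$ has $\ord_v(E)\ge1$.
\end{enumerate}
Moreover, $Y$ is of Fano type.
\end{lem}

\begin{proof}
Take a log resolution of $(X,B)$ that contains the divisors in (1) and maps to a smooth projective model of each of the finitely many fields $\cK_t$. The lc places have only finitely many centers on this resolution. So the model of $\cK_t$ carries an effective divisor $T_t$ containing the centers of all $\cK_t$-vertical lc places. Pass to a higher resolution $W$ on which the pullbacks of the $T_t$, the strict transform $\tilde B$ of $B$, and the reduced exceptional divisor $\mathrm{Ex}$ together have simple normal crossing support.

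The center on $W$ of an lc place $v$ is a stratum of the lc places that are divisors on $W$. No other component of the simple normal crossing divisor contains this stratum. If $v$ is $\cK_t$-vertical, the stratum lies in a component $E$ of the pullback of $T_t$. So $E$ is a $\cK_t$-vertical lc place, and $\ord_v(E)\ge1$.

Over $X$, the divisor $K_W+\tilde B+\mathrm{Ex}$ is $\Q$-linearly equivalent to an effective divisor supported exactly on the exceptional divisors that are not lc places. Its MMP over $X$ contracts these divisors and is an isomorphism outside them. In particular it is an isomorphism at the generic point of each stratum above. The output $Y$ satisfies (1) and (2).

Finally, for small $\lambda>0$ the pair $(Y,B_Y-\lambda\pi^*D)$ is klt with effective boundary. Its anti-log canonical class $\lambda\pi^*L$ is nef and big.
\end{proof}

We fix this model and write $B_Y=\sum b_EE$ and $\pi^*D=\sum d_EE$. Each component $E$ of $\pi^*D$ has $b_E\ge1/N$. Either it is an lc place, with $b_E=1$ and $d_E=A(E)$, or $d_E>\rho$. Therefore, for $t<\rho$ and any prime divisor $E$ on $Y$,
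\begin{equation}\label{eq:poles}
\text{if some $f\in\cA_t$ has a pole along $E$, then } d_E>t.
\end{equation}

\section{Main theorems}

We keep the notation of Section 2.

\subsection{A threshold on varieties with bounded singularities}
The following lemma shows that one number governs both birationality and its failure. Similar uses of the MMP together with the boundedness of Fano varieties appear in \cite{Bir23a}.

\begin{lem}\label{lem:threshold}
Given $n$ and $\delta>0$, there is an integer $C_1$ with the following property. Let $Z$ be a $\Q$-factorial $\delta$-lc projective variety of Fano type, with $1\le\dim Z\le n$. Let $Q\ge0$ be a nef and big $\Q$-divisor with reduced support $\Sigma$, such that $-K_Z-\delta\Sigma$ is pseudo-effective. Let $\mu>0$ be the least number for which $K_Z+\mu Q$ is pseudo-effective. Then:
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item the functions $f$ with $\dv(f)+C_1\mu Q\ge0$ generate $\bC(Z)$;
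\item the sum $\Sigma'$ of the components of $Q$ with coefficient greater than $C_1/\mu$ is not big.
\end{enumerate}
\end{lem}

\begin{proof}
The number $\mu$ is rational, since the pseudo-effective cone of $Z$ is rational polyhedral.

(1). The divisor $\mu Q-\delta\Sigma$ is pseudo-effective. Put $P=\lceil2/\delta\rceil\mu Q$, so that $P-2\Sigma$ is pseudo-effective. Write $P=P_1+P_2$ with $P_1=\lfloor P\rfloor-\Sigma$. The nonzero coefficients of $P_2$ lie in $[1,2)$, and $P_1\ge P-2\Sigma$ is pseudo-effective. Also $P-K_Z$ is big. Now apply Theorem \ref{thm:birkar}(1).

(2). By \eqref{eq:general}, choose $H\sim_\Q\frac\mu2Q$ with $(Z,H)$ being $\frac\delta2$-lc. As $K_Z+H$ is not pseudo-effective, its MMP ends with a Mori fiber space $Z'\to S$. A general fiber $G$ is a $\frac\delta2$-lc Fano variety, say of dimension $e$. The divisor $-K_G-\frac\mu2Q'|_G$ is ample, where $Q'$ is the pushforward of $Q$. Take $J$ as in Theorem \ref{thm:birkar}(2). Then
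\[
\tfrac\mu2\,Q'|_G\cdot J^{e-1}<-K_G\cdot J^{e-1}\le J^e\le C.
\]
Each horizontal component of $Q'$ restricts to a divisor of $J$-degree at least $1$, so its coefficient is at most $2C/\mu$. For $C_1\ge2C$, the pushforward of $\Sigma'$ is therefore vertical. Hence $\Sigma'$ is not big.
\end{proof}

\subsection{The fibrations defined by small log discrepancies}
Let $t<\rho$, and let $s$ be rational with $0<s\le1/t$. Define $\Theta_{t,s}=\sum\theta_EE$ on $Y$ by
\[
\theta_E=\begin{cases}\min\{b_E,\ sd_E/2\}&\text{if $E$ is $\cK_t$-vertical},\\ \min\{b_E,\ sd_E\}&\text{otherwise},\end{cases}
\]
and put
\[
P_{t,s}=s\pi^*D-\Theta_{t,s}.
\]
Thus $0\le P_{t,s}\le s\pi^*D$. The coefficient of $P_{t,s}$ along a $\cK_t$-vertical divisor $E$ is at least $sd_E/2$.

\begin{lem}\label{lem:adjoint}
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item The ample model of $P_{t,s}$ has function field $\cK_t$.
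\item Let $\cK$ be any of the fields $\cK_{t^*}$ with $t^*<\rho$, and let $0<\eta\le1$. Suppose every $\cK$-vertical lc place has $A\ge\eta/s$. Then there is a klt pair $(Y,\Lambda)$ with $K_Y+\Lambda\sim_\Q P_{t,s}$ such that
\[
A_{Y,\Lambda}(v)\ge\tfrac12\min\{1/N,\eta/2\}\quad\text{for every $\cK$-vertical prime divisor $v$}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1). The field in question is generated by the functions with poles only along $\Supp P_{t,s}$. The poles on $Y$ of an element of $\cA_t$ are $\cK_t$-vertical components of $\pi^*D$, and these lie in $\Supp P_{t,s}$. So the field contains $\cK_t$.

Conversely, let $f$ have poles only along $\Supp P_{t,s}$, and let $A(E)\le t$. Then $E$ lies on $Y$, and $sd_E\le1=b_E$. If $E$ is not $\cK_t$-vertical, it is not a component of $P_{t,s}$, so $\ord_E(f)\ge0$. If $E$ is $\cK_t$-vertical, then $\ord_E$ is nonnegative and nontrivial on $\cA_t$, so some nonzero $f_E\in\cA_t$ vanishes along $E$. Multiplying $f$ by a high power of the product of these $f_E$ gives an element of $\cA_t$. Hence $f\in\cK_t$.

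(2). The boundary $\Lambda_0=B_Y-\Theta_{t,s}$ is effective. It is klt because $(Y,B_Y)$ is dlt and $\theta_E>0$ on $\lfloor B_Y\rfloor$. Let $v$ be $\cK$-vertical. If $v$ is not an lc place, then $A_{Y,\Lambda_0}(v)\ge1/N$. If it is, take $E$ as in Lemma \ref{lem:dlt}(2). Then
\[
A_{Y,\Lambda_0}(v)=\ord_v(\Theta_{t,s})\ge\theta_E\ge\min\{1,sA(E)/2\}\ge\eta/2.
\]
Now add a general divisor $\Q$-linearly equivalent to $s\pi^*D$, as in \eqref{eq:general}.
\end{proof}

\begin{lem}\label{lem:base}
Let $Y\dashrightarrow Y'$ be a birational contraction, and let $Y'\to Z_0$ be a contraction with $\dim Z_0>0$. Let $Z$ be a small $\Q$-factorialization of $Z_0$.
\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item Let $\Sigma$ be a reduced divisor on $Z$, each of whose components is dominated by a component of the pushforward of $\pi^*D$. Then $-K_Z-\frac1N\Sigma$ is pseudo-effective.
\item Suppose an lc place restricts to a positive multiple of $\ord_u$, where $u$ is a prime divisor on a resolution $\sigma\colon Z'\to Z$. Then $\sigma^*(-K_Z)-A_Z(u)\,u$ is pseudo-effective.
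\end{enumerate}
\end{lem}

\begin{proof}
The pushforward $(Y',B')$ of $(Y,B_Y)$ is lc and crepant to $(X,B)$. Taking $Z'$ high enough, the canonical bundle formula gives $K_{Z'}+B_{Z'}+M_{Z'}\sim_\Q0$ with $M_{Z'}$ nef.

If a prime divisor $E$ on $Y'$ dominates a prime divisor $\Gamma$ on $Z$, then the coefficient of $\Gamma$ in $B_Z$ is at least $b_E$. So $B_Z\ge\frac1N\Sigma$, which gives (1).

For (2), put $G=K_{Z'/Z}+B_{Z'}\sim_\Q\sigma^*(-K_Z)-M_{Z'}$. Then $-G$ is $\sigma$-nef and $\sigma_*G\ge0$, so $G\ge0$ by the negativity lemma. The coefficient of $u$ in $B_{Z'}$ is $1$, so its coefficient in $G$ is $A_Z(u)$.
\end{proof}

The next lemma is the inductive step.

\begin{lem}\label{lem:step}
Given $0<\eta\le1$, there is $C=C(n,q,\eta)$ with the following property. Let $t<\rho$ be a positive rational number with $k=\kappa(t)\ge1$. Suppose every $\cK_t$-vertical lc place has $A\ge\eta t$. Then there is a rational number $t'>t$ such that:
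\begin{enumerate}[label=\emph{(\arabic*)},nosep]
\item $V_m\cap\cK_t$ generates $\cK_t$ whenever $m\ge C/t'$;
\item if $t'<\rho$, then $\kappa(t')<k$;
\item every $\cK_t$-vertical lc place has $A\ge\alpha(X,\Delta)\,t'/C$.
\end{enumerate}
Moreover, let $Z_0$ be the ample model of $P_{t,1/t}$, with its ample $\Q$-divisor $Q$. Then
\begin{enumerate}[label=\emph{(\arabic*)},nosep,start=4]
\item $-K_{Z_0}\cdot Q^{k-1}\le C\,Q^k$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $s=1/t$ and $P=P_{t,s}$. Take $\Lambda$ from Lemma \ref{lem:adjoint}(2), with $\cK=\cK_t$. A $P$-MMP gives $Y\dashrightarrow Y'$ and a contraction $g\colon Y'\to Z_0$. The pushforward of $P$ equals $g^*Q$, with $Q$ effective and ample, and $\bC(Z_0)=\cK_t$.

Log discrepancies of $(Y,\Lambda)$ do not decrease in this MMP. So Theorem \ref{thm:BC} applies to $g$, with a rational $\delta=\delta(n,q,\eta)\le1/N$. Hence a small $\Q$-factorialization $Z$ of $Z_0$ is $\delta$-lc. We write $Q$ also for its pullback to $Z$. By Lemma \ref{lem:base}(1), we can apply Lemma \ref{lem:threshold} to $(Z,Q)$. With its $\mu$ and $C_1$, define
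\[
t'=\frac{2C_1}{\delta\mu s}.
\]
On a common resolution, the pullbacks of $Q$, $P$ and $D$ satisfy
\begin{equation}\label{eq:compare}
Q\le P\le sD.
\end{equation}
So the functions in Lemma \ref{lem:threshold}(1) lie in $V_m$ once $m\ge C_1\mu s=2C_1^2/(\delta t')$. This proves (1).

Let $t''=\max\{t,t'\}$, and suppose $t''<\rho$. Let $f\in\cA_{t''}\subset\cK_t$ have a pole along a prime divisor $\Gamma\subset Z$. Choose a prime divisor $E$ on $Y'$ dominating $\Gamma$. It is a $\cK_t$-vertical divisor on $Y$, and $f$ has a pole along it. So $d_E>t''$ by \eqref{eq:poles}. The multiplicity of $E$ in $g^*\Gamma$ is at most $1/\delta$. Thus the coefficient of $\Gamma$ in $Q$ is at least
\[
\delta sd_E/2>\delta st'/2=C_1/\mu.
\]
So the elements of $\cA_{t''}$ have poles only along the divisor $\Sigma'$ of Lemma \ref{lem:threshold}(2), which is not big. Hence $\kappa(t'')<k$. This rules out $t''=t$, so $t'>t$, and it proves (2).

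The inequality $t'>t$ says that $\mu<2C_1/\delta$. Intersecting the pseudo-effective divisor $K_Z+\mu Q$ with $Q^{k-1}$ gives (4).

Finally, let $v$ be a $\cK_t$-vertical lc place. Its restriction to $\cK_t$ is a positive multiple of $\ord_u$ for a prime divisor $u$ over $Z$, and $A_Z(u)\ge\delta$. Since $K_Z+\mu Q$ is pseudo-effective, Lemma \ref{lem:base}(2) shows that $\sigma^*(\mu Q)-\delta u$ is pseudo-effective. By \eqref{eq:compare}, we get
\[
T(v)\ge\frac{\delta}{\mu s}=\frac{\delta^2t'}{2C_1}.
\]
Now (3) follows from $A(v)\ge\alpha(X,\Delta)T(v)$.
\end{proof}

\begin{thm}\label{thm:bir}
There is $C=C(n,q)$ such that $V_m$ generates $\bC(X)$ for $m\ge C/\tau_n$. Moreover $m_n\asymp1/\tau_n$, $L^n\ge\tau_n^n/C$, and $\min\{1,\alpha(X,\Delta)\}\,\tau_n\le C\mld(X,\Delta)$.
\end{thm}

\begin{proof}
Choose a rational $t$ with $0<t<\min\{\rho,\mld(X,\Delta)\}$. Then $\cK_t=\bC(X)$, and Lemma \ref{lem:step} applies with $\eta=1$. If $t'<\rho$, then $\tau_n\le t'$ by part (2). In every case $\rho\tau_n\le t'$. So the first assertion follows from part (1), and the next two follow from Lemma \ref{lem:easy}.

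If $\mld(X,\Delta)<1/N$, it is attained by an lc place, and the last assertion follows from part (3). Otherwise it holds because $\tau_n\le1$.
\end{proof}

\subsection{The volume}
The next lemma bounds a volume linearly in the volume of the base. Over a curve, arguments of this kind go back to \cite{Jia21}. We reduce to that case by log-concavity.

\begin{lem}\label{lem:fibervol}
Given $n$, $\delta>0$ and $\mu_0>0$, there is $C$ with the following property. Let $(Z,H)$ be a $\Q$-factorial projective $\delta$-lc pair of dimension at most $n$, with $H$ big. Let $f\colon Z\to S$ be a contraction with $k'=\dim S<\dim Z$. Suppose $K_Z+H\sim_\Q f^*Q$ with $Q$ ample, and $-K_S\cdot Q^{k'-1}\le\mu_0Q^{k'}$ if $k'>0$. Then $\vol(H)\le C\,Q^{k'}$, where $Q^0=1$.
\end{lem}

\begin{proof}
Let $G$ be a general fiber, of dimension $e$. By Theorem \ref{thm:birkar}(2), $\vol(H|_G)$ is bounded. There is also a rational $c=c(n,\delta)\in(0,1)$ such that $(G,H|_G+c\Gamma)$ is klt for all $0\le\Gamma\sim_\Q H|_G$. This settles the case $k'=0$, so assume $k'>0$.

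By Fujita approximation, it suffices to bound $M^{e+k'}$, where $\nu\colon\tilde Z\to Z$ is a resolution and $M\le\nu^*H$ is an ample $\Q$-divisor. Put
\[
a_j=M^{e+j}\cdot(\nu^*f^*Q)^{k'-j},\qquad 0\le j\le k'.
\]
Let $\tilde G$ be a general fiber of $\tilde Z\to S$. Then $0<a_0=(M^e\cdot\tilde G)\,Q^{k'}\le CQ^{k'}$. The Khovanskii--Teissier inequalities give $a_{k'}\le a_0(a_1/a_0)^{k'}$. So it remains to bound $a_1/a_0$.

Let $T\subset S$ be a smooth curve cut out by $k'-1$ general members of a very ample system $|lQ|$. Let $Z_T$ and $\tilde Z_T$ be its preimages. By \cite[Thm.\ 2.2.15]{Laz04}, the divisor $M|_{\tilde Z_T}-\lambda\tilde G$ is big for every rational $\lambda>0$ with
\[
\lambda<\frac{M^{e+1}\cdot\tilde Z_T}{(e+1)\,M^e\cdot\tilde G}=\frac{a_1}{(e+1)a_0}\,(Q\cdot T).
\]
For such $\lambda$, choose $0\le\Gamma\sim_\Q H|_{Z_T}-\lambda G$. The pair $(Z_T,(1-c)H|_{Z_T}+c\Gamma)$ is klt over the generic point of $T$. Its log canonical divisor is $\Q$-linearly equivalent to the pullback of a divisor of degree
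\[
\deg K_T+(Q-K_S)\cdot T-c\lambda.
\]
The discriminant is effective and the moduli part is nef. Hence $c\lambda\le(Q-K_S)\cdot T\le(1+\mu_0)(Q\cdot T)$. Therefore $a_1/a_0\le(e+1)(1+\mu_0)/c$.
\end{proof}

\begin{thm}\label{thm:volume}
Suppose $\alpha(X,\Delta)\ge\alpha_0>0$. Then $L^n\asymp\tau_1\cdots\tau_n$, $m_d\asymp1/\tau_d$ for all $d$, and $\tau_n\asymp\mld(X,\Delta)$. The constants depend only on $n$, $q$ and $\alpha_0$.
\end{thm}

\begin{proof}
The last assertion follows from Theorem \ref{thm:bir}. Below, $C$ denotes various constants depending only on $n,q,\alpha_0$.

\emph{Step 1: the scales.} Start with a rational $t_0$ with $0<t_0<\min\{\rho,\mld(X,\Delta)\}$, and with $\eta_0=1$. Given $t_i<\rho$ with $\kappa(t_i)\ge1$, let $t_{i+1}$ be the number $t'$ of Lemma \ref{lem:step}. By part (3) of that lemma,
\begin{equation}\label{eq:vertical}
\text{every $\cK_{t_i}$-vertical lc place has } A\ge\eta_{i+1}t_{i+1},
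\end{equation}
where $\eta_{i+1}=\min\{1,\alpha_0/C(n,q,\eta_i)\}$. The fields $\cK_t$ decrease with $t$, so we can continue with $t_{i+1}$ and $\eta_{i+1}$. We stop at the first $r$ with $t_r\ge\rho$ or $\kappa(t_r)=0$. By part (2), $r\le n$, so all the $\eta_i$ are bounded below.

Put $k_i=\kappa(t_i)$ for $i<r$, put $k_r=0$, and put $u_i=\min\{t_i,1\}$. Let $k_{i+1}<d\le k_i$. Then $\tau_d\le u_{i+1}/\rho$ by the definition of $\tau_d$. Also $m_d\le C/u_{i+1}$ by Lemma \ref{lem:step}(1). Together with Lemma \ref{lem:easy}, this gives
\begin{equation}\label{eq:scales}
\tau_d\asymp u_{i+1}\asymp1/m_d\qquad(k_{i+1}<d\le k_i),
\end{equation}
and $L^n\ge\tau_1\cdots\tau_n/C$.

\emph{Step 2: comparing consecutive scales.} For $t_i<\rho$, define
\[
w_i=\limsup_{m\to\infty}\frac{\dim(V_m\cap\cK_{t_i})}{m^{k_i}/k_i!}.
\]
Then $w_0=L^n$, and $w_i=1$ if $k_i=0$. We claim that if $t_{i+1}<\rho$, then
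\begin{equation}\label{eq:step}
w_i\le C\,t_{i+1}^{\,k_i-k_{i+1}}\,w_{i+1}.
\end{equation}

Put $s=1/t_{i+1}$, $P=P_{t_{i+1},s}$ and $\tilde P=P_{t_i,s}$. Every $\cK_{t_{i+1}}$-vertical divisor is $\cK_{t_i}$-vertical, so
\[
0\le\tilde P-P\le B_Y.
\]
By \eqref{eq:vertical} and Lemma \ref{lem:adjoint}(2), we have $P\sim_\Q K_Y+\Lambda$, where $(Y,\Lambda)$ is klt and its $\cK_{t_i}$-vertical log discrepancies are bounded below.

Run a $P$-MMP, and then a $\tilde P$-MMP over the ample model $S$ of $P$. The composite $Y\dashrightarrow Y'$ is a $(P+\lambda\tilde P)$-MMP for small $\lambda>0$. It does not decrease the log discrepancies of $(Y,\Lambda)$. We obtain contractions
\[
Y'\xrightarrow{\ g\ }Z_0\longrightarrow S,
\]
where $Z_0$ is the ample model of $P+\lambda\tilde P$. This divisor has the same support as $\tilde P$. So by Lemma \ref{lem:adjoint}(1), $\bC(Z_0)=\cK_{t_i}$ and $\bC(S)=\cK_{t_{i+1}}$. The pushforward of $P$ is the pullback of an effective ample divisor $Q$ on $S$. The pushforward of $\tilde P$ is $g^*\tilde Q$ for an effective divisor $\tilde Q$ on $Z_0$.

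Apply Theorem \ref{thm:BC} to $g$, and pass to a small $\Q$-factorialization $Z$ of $Z_0$, with the induced map $f\colon Z\to S$. We get a $\delta$-lc pair $(Z,H)$, with $\delta$ bounded below, such that $K_Z+H\sim_\Q f^*Q$. The divisor $H$ is big since $Z$ is of Fano type. Lemma \ref{lem:step}(4) at the scale $t_{i+1}$ verifies the remaining hypothesis of Lemma \ref{lem:fibervol}. Hence
\[
\vol(H)\le C\,Q^{k_{i+1}}\le C\,s^{k_{i+1}}w_{i+1}.
\]
The second inequality holds by \eqref{eq:compare}: sections of $jQ$ lie in $V_m\cap\cK_{t_{i+1}}$ for $m\ge js$.

Let $\Sigma$ be the reduced support of $\tilde Q$ on $Z$. Since $\tilde P-P$ has coefficients at most $1$, we have $\tilde Q\le f^*Q+\Sigma$. By Lemma \ref{lem:base}(1), $-NK_Z-\Sigma$ is pseudo-effective. Therefore $NH-\tilde Q$ is pseudo-effective.

An element of $V_m\cap\cK_{t_i}$ has only $\cK_{t_i}$-vertical poles. So its polar divisor is at most $(2m/s)\tilde P$ on $Y$, and at most $(2m/s)\tilde Q$ on $Z$. Thus
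\[
w_i\le(2/s)^{k_i}\vol(\tilde Q)\le(2N/s)^{k_i}\vol(H),
\]
and \eqref{eq:step} follows.

\emph{Step 3: the last scale.} If $t_r<\rho$, then $w_r=1$. Suppose instead that $t_r\ge\rho$, so that $u_r\asymp1$. Take a general point $x\in X$, at which the rational map to a smooth model of $\cK_{t_{r-1}}$ is a smooth morphism. The order of vanishing at $x$ has log discrepancy $n$. So a nonzero element of $V_m$ vanishes at $x$ to order at most $mn/\alpha_0$. Hence $V_m\cap\cK_{t_{r-1}}$ injects into the jets of that order at a smooth point of a variety of dimension $k_{r-1}$. This gives $w_{r-1}\le C$.

In both cases, \eqref{eq:step} and \eqref{eq:scales} give
\[
L^n\le C\prod_{i=0}^{r-1}u_{i+1}^{\,k_i-k_{i+1}}\le C\,\tau_1\cdots\tau_n.\qedhere
\]
\end{proof}

\subsection{Degenerations}
We now drop the assumption on $\alpha$, and write $h(m)=\dim V_m$. We show that the growth of $h$ detects $d(m)$. The many-point argument in the next proof is due to K\"uchle \cite{Kuc96}.

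\begin{lem}\label{lem:growth}
There is $c_0=c_0(n)>0$ with the following property. Let $m$ be a positive multiple of $N$, and let $a\ge3n$ and $b\ge1$ be integers with $d(m)=d(abm)=d$. Then
\[
c_0b^d\le\frac{h(abm)}{h(am)}\le c_0^{-1}b^d.
\]
\end{lem}

\begin{proof}
If $d=0$, both values of $h$ equal $1$. So assume $d\ge1$. Let $j,m'\in\{am,abm\}$. Choose a smooth projective model $Z$ of $\bC(V_j)$ on which $V_m$ and $V_j$ define base point free systems. Let $M_m$ and $M_j$ be the polar divisors of general members of $V_m$ and $V_j$, and put $Q=M_j/j$. Then $Q$ is effective, nef and big. We have $Q\ge M_m/m$, so $Q^d\ge m^{-d}$. The lower bound for the degree of a nondegenerate variety gives
\[
h(j)\le M_j^d+d\le(n+1)j^dQ^d.
\]
It therefore suffices to prove
\begin{equation}\label{eq:many}
h(m')\ge\frac{(m')^dQ^d}{2(3n)^n},
\end{equation}
and to apply this with $(j,m')=(am,abm)$ and $(j,m')=(abm,am)$.

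Put $\gamma=d/m'$ and $p=\lfloor Q^d/(3\gamma)^d\rfloor$. Since $3\gamma\le1/m$, we have $p\ge1$, and $p$ is at least the right side of \eqref{eq:many}. Take very general points $z_1,\dots,z_p\in Z$. We claim that every irreducible curve $T\subset Z$ satisfies
\begin{equation}\label{eq:seshadri}
Q\cdot T\ge\gamma\sum_i\mathrm{mult}_{z_i}T.
\end{equation}
Suppose $T$ contains exactly one point $z_i$. The map given by $V_m$ is an immersion at $z_i$, and $z_i\notin\Supp(Q-M_m/m)$. So $Q\cdot T\ge M_m\cdot T/m\ge\mathrm{mult}_{z_i}(T)/m$.

Suppose $T$ contains several of the points, and let $z_i$ be one where its multiplicity is smallest. As $p(2\gamma)^d<Q^d$, there is $0\le\Xi\sim_\Q Q$ with multiplicity at least $2\gamma$ at all the other points. Since $z_i$ is very general with respect to the others, we may assume $z_i\notin\Supp\Xi$. Then $T\not\subset\Supp\Xi$, and $Q\cdot T\ge2\gamma\sum_{l\ne i}\mathrm{mult}_{z_l}T$. This proves \eqref{eq:seshadri}.

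Let $\varphi\colon W\to X$ be a resolution with a morphism $f\colon W\to Z$, chosen independently of the $z_i$. Write $K_W+\Delta_W=\varphi^*(K_X+\Delta)$. We may assume that $\Delta_W$ and $f^*Q$ together have simple normal crossing support. Put
\[
G=\lceil m'f^*Q-\Delta_W\rceil\ge0.
\]
Blow up the smooth fibers $f^{-1}(z_i)$ to get $W'$, with exceptional divisors $F_i$. If $d=1$, these are the fibers themselves. Omitting pullbacks,
\[
G-\sum F_i\sim_\Q K_{W'}+\{\Delta_W-m'f^*Q\}+L+\Big(m'Q-d\sum F_i\Big).
\]
The last term is nef by \eqref{eq:seshadri}, and $L$ is nef and big. By Kawamata--Viehweg vanishing, $H^0(W,G)$ surjects onto $\bigoplus_iH^0(F_i,G|_{F_i})$. Each summand is nonzero, because $G\ge0$ and $F_i\not\subset\Supp G$. So $h^0(W,G)\ge p$.

Finally, $f^*Q\le\varphi^*D$, so
\[
\varphi_*G\le\lceil m'D-\Delta\rceil=m'B-\lfloor(m'+1)\Delta\rfloor\le m'D.
\]
For the last inequality, let $\beta=1-a'/(ql)$ be a coefficient of $\Delta$. Then $m'\beta\in\frac1l\Z$ and $\beta\ge1-\frac1l$, so $\lfloor(m'+1)\beta\rfloor\ge m'\beta$. Thus $H^0(W,G)\subset V_{m'}$, which proves \eqref{eq:many}.
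\end{proof}

\begin{thm}\label{thm:degen}
Let $(X,\Delta)$ and $(X_0,\Delta_0)$ be log Fano pairs with the same function $h$ on positive multiples of $N$. Then $m_d(X_0,\Delta_0)\asymp m_d(X,\Delta)$ for all $d$, and
\[
\mld(X_0,\Delta_0)\ge c\cdot\min\{1,\alpha(X_0,\Delta_0)\}\cdot\mld(X,\Delta),
\]
with constants depending only on $n$ and $q$. The hypothesis holds for any two fibers of a family as in Theorem \ref{main3}.
\end{thm}

\begin{proof}
Fix an integer $b>\max\{3n,c_0^{-2}\}$. Consider the degrees $b^{2i}m_d(X,\Delta)$ for $0\le i\le2n+1$. The function $d(\cdot)$ of $X$ and its counterpart $d_0(\cdot)$ for $X_0$ are nondecreasing with values in $\{0,\dots,n\}$. So there are two consecutive degrees $m$ and $b^2m$ in this list between which neither function changes. Applying Lemma \ref{lem:growth} to both pairs, with $a=b$, gives
\[
c_0b^{d(m)}\le h(b^2m)/h(bm)\le c_0^{-1}b^{d_0(m)}.
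\]
Hence $d_0(m)\ge d(m)\ge d$, and so $m_d(X_0,\Delta_0)\le b^{4n}m_d(X,\Delta)$. The reverse bound follows by symmetry.

By Theorem \ref{thm:bir}, $\tau_n(X_0,\Delta_0)\asymp\tau_n(X,\Delta)\ge\mld(X,\Delta)$. The last assertion of that theorem, applied to $(X_0,\Delta_0)$, gives the bound on $\mld(X_0,\Delta_0)$.

Now let $(\mathcal X,\mathcal D)$ be a family as in Theorem \ref{main3}. It is klt by inversion of adjunction. For $q\mid m$, the divisor $-m(K_{\mathcal X}+\mathcal D)$ is integral and $\Q$-Cartier. So its sheaf is Cohen--Macaulay \cite[Cor.\ 5.25]{KM98}, and it restricts to the divisorial sheaf of $mL$ on each fiber. The higher cohomology on the fibers vanishes by Kawamata--Viehweg vanishing. By flatness, $h(m)$ is constant in the family.
\end{proof}

\subsection{Local volumes}

\begin{cor}\label{cor:local}
Let $x\in(X,\Delta)$ be a klt singularity of dimension $n+1$ with $q\Delta$ integral. Then some Koll\'ar component $E$ over $x$ satisfies $\hvol(x,X,\Delta)\asymp A_{X,\Delta}(E)\prod_d\tau_d(E,\Delta_E)$, with constants depending only on $n$ and $q$.
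\end{cor}

\begin{proof}
By \cite{XZ25,LX18}, the minimizer of $\hvol$ has a finitely generated graded ring. It defines a K-semistable cone $o\in(X_0,\Delta_0)$ with the same local volume. Nearby rational perturbations of the minimizer are Koll\'ar components with the same degeneration. Choose such an $E$ with $\hvol(\ord_E)\le2\hvol(x,X,\Delta)$.

Then $(X_0,\Delta_0)$ is an orbifold cone over the log Fano pair $(E,\Delta_E)$. By adjunction, the coefficients of $\Delta_E$ lie in $\Phi_q$. With $L_E=-(K_E+\Delta_E)$, we have $\hvol(\ord_E)=A_{X,\Delta}(E)\,L_E^n$. By Theorem \ref{thm:volume}, it suffices to bound $\alpha(E,\Delta_E)$ below. This is an Izumi type estimate as in \cite{Zhu24}, and we include the argument.

Let $F$ be a prime divisor over $E$. Let $a=A_{E,\Delta_E}(F)$, and let $T$ be its pseudo-effective threshold. Let $\nu$ be the probability measure on $[0,T]$ with
\[
\nu([y,T])=\vol(L_E-yF)/L_E^n.
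\]
By concavity of $\vol^{1/n}$, this is at least $(1-y/T)^n$. So $\nu([0,y))\le ny/T$.

For $\lambda\ge0$, let $w_\lambda$ be the valuation on the cone taking the value $m+\lambda\ord_F(s)$ on $s\in H^0(E,mL_E)$. It has log discrepancy $1+\lambda a$, and $\hvol(w_0)=\hvol(\ord_E)$. For $\lambda>0$, the volume formula of \cite{Li17} and integration by parts give
\[
\frac{\vol(w_\lambda)}{\vol(w_0)}=\int\frac{d\nu(y)}{(1+\lambda y)^{n+1}}\le\frac nT\int_0^\infty\frac{dy}{(1+\lambda y)^{n+1}}=\frac1{\lambda T}.
\]
Taking $\lambda=1/a$, we get
\[
\tfrac12\hvol(w_0)\le\hvol(o,X_0,\Delta_0)\le\hvol(w_{1/a})\le2^{n+1}\frac aT\,\hvol(w_0).
\]
Thus $\alpha(E,\Delta_E)\ge2^{-n-2}$.
\end{proof}

\section{Examples}

The first example shows that our estimates are sharp. The second is a collapse with no underlying lattice. The third shows that the assumption on $\alpha$ is needed.

\begin{exmp}\label{ex:toric}
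Let $\Lambda\subset\Q^n$ be a lattice containing $\Z^n$. Let $(X,\Delta)$ be the quotient of $(\mathbb P^1)^n$ by the subgroup $\Lambda/\Z^n$ of the torus, with its branch divisor. It is K-semistable with standard coefficients, and
\[
L^n=\frac{2^nn!}{[\Lambda:\Z^n]}.
\]
The divisors with $A<1$ are toric, and a primitive vector $u\in\Lambda$ has log discrepancy $\|u\|_1$. Hence $\kappa(t)$ is the codimension of the span of $\{u\in\Lambda:\|u\|_1\le t\}$. So $\tau_n\le\dots\le\tau_1$ are the successive minima of $\Lambda$ for the $\ell^1$-norm.

Now let $n\ge2$ and $k\ge2$. Put $r=k^n+1$ and $\Lambda=\Z^n+\Z\cdot\frac1r(1,k,\dots,k^{n-1})$. Then $\Delta=0$. A vector $y/r\in\Lambda$ satisfies $y_{i+1}\equiv ky_i\pmod r$. If all $|y_i|<k^{n-1}/2$, these congruences are equalities, which forces $y=0$. So $X$ is $\epsilon$-lc with $\epsilon=1/(4k)$, while $(-K_X)^n\le8^nn!\,\epsilon^n$. Birationality of $|-mK_X|$ requires $m^n(-K_X)^n\ge1$. Thus the orders $\epsilon^n$ and $1/\epsilon$ obtained from Theorem \ref{main2} are optimal, even for K-semistable varieties.

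At the other extreme, take $\Lambda=\Z^n+\Z\cdot\frac1r(1,\dots,1)$ with $r\ge n$. Then $\mld(X)=n/r\asymp(-K_X)^n$.
\end{exmp}

\begin{exmp}\label{ex:cubic}
Let $E\subset\mathbb P^2$ be a smooth cubic, and let $\Delta=(1-1/k)E$ with $k\ge2$. Then
\[
A_{\mathbb P^2,\Delta}=\Big(1-\frac1k\Big)A_{\mathbb P^2,E}+\frac1kA_{\mathbb P^2},\qquad L\sim_\Q-\frac1kK_{\mathbb P^2}.
\]
So the pair is K-semistable, and $E$ is the only divisor with $A<1$. This one divisor makes $\kappa(t)$ drop from $2$ to $0$. Hence $\tau_1=\tau_2=1/k$, in agreement with $L^2=9/k^2$.
\end{exmp}

\begin{exmp}
On $\mathbb P(1,1,k)$ with $k\ge3$, the only divisor with $A<1$ is the negative section $E$ of the Hirzebruch surface $\mathbb F_k$. The divisor $-(K_{\mathbb F_k}+E)$ is big, so $\tau_1=\tau_2=1$. But the volume $(k+2)^2/k$ is unbounded. So the volume estimate in Theorem \ref{main1} needs a lower bound on $\alpha$.

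For a Markov triple $a\le b\le c$, the surface $\mathbb P(a^2,b^2,c^2)$ is a $\Q$-Gorenstein degeneration of $\mathbb P^2$ \cite{HP10}, and its minimal log discrepancy is $1/c$. So the factor involving $\alpha$ cannot be removed from Theorem \ref{main3}.
\end{exmp}

\end{document}
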